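# Local times and level sets of Weierstrass functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $b\ge2$ be an integer and $0<\alpha<1$. We prove that the Weierstrass function $\sum b^{-\alpha n}\cos(2\pi b^nx)$ has a local time, which lies in $L^p$ for every $p<\infty$. Almost every nonempty level set has Hausdorff dimension $1-\alpha$, and no level set has larger dimension. For $\alpha<1/2$ the local time is Hölder continuous and the graph has positive and finite $(2-\alpha)$-dimensional Hausdorff measure. In that range this answers a question of Ren and Shen. The cosine may be replaced by any real analytic periodic function for which the sum is not analytic.

## 1. Introduction

Fix an integer $b\ge2$ and $0<\alpha<1$, and put
$$s=1-\alpha,\qquad a=b^{-\alpha},\qquad \gamma=b^{-s}=\frac1{ab}.$$
Let $\phi$ be real analytic and $1$-periodic, and let
$$W(x)=\sum_{n\ge0}a^n\phi(b^nx).$$
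**We assume throughout that $W$ is not real analytic.** For $\phi(x)=\cos2\pi x$ this holds for all $b$ and $\alpha$. For any nonconstant $\phi$ and any $b$, it excludes only finitely many $\alpha$ [RS].

The *occupation measure* of $F:[0,1]\to\mathbb R$ is the image of Lebesgue measure under $F$. If it has a density, that density is the *local time* of $F$. Geman and Horowitz [GH] remarked in 1980 that the theory of local times is hard to apply to particular nonrandom functions, and asked which Fourier series have one. We settle this for Weierstrass functions, together with the related problem of the dimension of their level sets.

### Previous results

The graph of $W$ has Hausdorff dimension $2-\alpha$. This is due to Shen [She] for the cosine and to Ren and Shen [RS] for analytic $\phi$. It was recently extended to finitely smooth $\phi$ [LPTX], and to noninteger $b$ by Iuzhakov and by Liu (see [L]). These theorems give neither absolute continuity nor a lower bound for horizontal level sets. Ren and Shen ask whether the $(2-\alpha)$-dimensional Hausdorff measure of the graph is zero [RS, §1, Problem 2].

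Local times are known for some self-affine functions [Be], some Takagi-type functions [IPP], and Weierstrass series with random coefficients [Ro]. At the endpoint $\alpha=1$ the occupation measure can be singular (see [Bu]).

Anttila, Bárány and Käenmäki [ABK] conjectured that, for a *prevalent* Lipschitz $\phi$, almost every nonempty level set of $W$ has dimension $1-\alpha$. The best result we know of is due to Buczolich, Käenmäki and Maga [BKM]. For prevalent Lipschitz $\phi$, they prove that:

- the occupation measure is absolutely continuous;
- a positive-measure set of level sets have dimension $1-\alpha$;
- if $\alpha<1/2$, every level set has upper box dimension at most $1-\alpha$.

Prevalence gives no information about a specified $\phi$. For the cosine, Chrontsios-Garitsis [C] proved that every level set has Assouad dimension less than $1$, and that the graph has Assouad dimension less than $2$.

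### New results

Let $g:[0,1]\to\mathbb R$ be any Lipschitz function, and put $F=W+g$ on $[0,1]$. The main case is $g=0$.

**Theorem 1.** *For every $0<\alpha<1$:*

*(a) $F$ has a local time $f$, and $f\in L^p(\mathbb R)$ for all $1\le p<\infty$.*

*(b) Every level set $F^{-1}(y)$ has Assouad dimension, and hence upper box dimension, at most $1-\alpha$.*

*(c) For Lebesgue almost every $y\in F([0,1])$, we have $f(y)>0$ and $\dim_HF^{-1}(y)=1-\alpha$.*

**Theorem 2.** *If $\alpha<1/2$, then $f$ has a Hölder continuous version, and*
$$0<\mathcal H^{2-\alpha}(\operatorname{graph}F)<\infty .$$
*Moreover, there are $c,C>0$ such that $cf(y)\le\mathcal H^{1-\alpha}(F^{-1}(y))\le C$ for every $y$.*

So the answer to the question of Ren and Shen is negative for $\alpha<1/2$. We do not decide it for $\alpha\ge1/2$.

As a by-product we obtain the exact value of the dimension estimated in [C] and asked for in [Fr, Question 17.11.1].

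**Corollary 3.** *For every $0<\alpha<1$, the graph of $F$ has Assouad dimension $2-\alpha$.*

### Method

We start from the key idea of [C]. A $b$-adic translation leaves the high frequencies of $W$ unchanged, while the rescaled low frequencies are uniformly Lipschitz. Hence certain pairs of subintervals cannot both meet one level set, and this exclusion can be iterated. In [C] it removes a fixed proportion of the subintervals at each step.

We count the pairs that are *not* excluded. The resulting bound is sharp, but holds only for most choices of the preceding digits. In §3 we show that this suffices, provided "most" holds relative to every family of digit strings of a given growth rate. We apply this principle to the slopes of the low-frequency parts (§4) and then to level sets (§5).

Pair counting goes back to Kaufman [K] and, for these slope functions, to Tsujii [T]. The passage from typical slices to all slices is in the spirit of Shmerkin [Shm] and Wu [Wu]. Section 6 uses an $L^2$ average over directions in the style of [Fa]. As in [Shm], it then combines a small power decay with almost optimal mass bounds. Apart from textbook facts, the only result we import is (2.5) below.

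## 2. Preliminaries

Let $\Lambda=\{0,\dots,b-1\}$. For $w=w_1\cdots w_n\in\Lambda^n$, write $|w|=n$ and
$$[w]=\sum_iw_ib^{-i},\qquad\tau_w(z)=[w]+b^{-n}z,\qquad I_w=\tau_w([0,1]).$$
For a finite or left-infinite word $u$, let $u\langle k\rangle$ be the word formed by its last $k$ digits. For $z\in\mathbb R$, set
$$Y_u(z)=\sum_{k=1}^{|u|}\gamma^k\phi'(\tau_{u\langle k\rangle}z),\qquad\Phi_u(z)=\int_0^zY_u .$$
Then $|Y_u|\le\kappa(1-\gamma^{|u|})$, where $\kappa=\|\phi'\|_\infty/(ab-1)$. Each derivative of $Y_u$ is bounded on $\mathbb R$, uniformly in $u$. Also
$$Y_{uw}=Y_w+\gamma^{|w|}Y_u\circ\tau_w,\qquad\|Y_{uw}^{(j)}-Y_w^{(j)}\|_\infty\le C_jb^{-(s+j)|w|}.\tag{2.1}$$

Fix $A\ge\kappa$, and let $\mathcal G$ be the class of $A$-Lipschitz functions on $\mathbb R$. It suffices to prove the theorems for $g\in\mathcal G$. Constants $c,C>0$ may depend on $b,\alpha,\phi,A$ and on fixed parameters such as $\eta$. They never depend on $g$, on words or their lengths, or on the growth rate $h$ used below.

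Since $W$ is $\alpha$-Hölder, there is $H$ such that
$$|(W+g)(z)-(W+g)(z')|\le H|z-z'|^\alpha\qquad(g\in\mathcal G,\ |z-z'|\le1).$$

### Rescaling

Let $P_n(z)=\sum_{j<n}a^j\phi(b^jz)$. For $g\in\mathcal G$ and $|w|=n$, put $g_w=a^{-n}(P_n+g)\circ\tau_w$. By periodicity,
$$(W+g)\circ\tau_w=a^n(W+g_w),\qquad g_w'=Y_w+\gamma^ng'\circ\tau_w\quad\text{a.e.}\tag{2.2}$$
It follows that $g_w\in\mathcal G$, that $(g_v)_u=g_{vu}$, and that
$$\operatorname{Lip}(g_{vu}-\Phi_u)\le A\gamma^{|u|}.\tag{2.3}$$

Define the *slice*
$$S_n(g)=\{x\in\Lambda^n:\ |(W+g)(z)|\le a^n\text{ for some }z\in I_x\}.$$
For $|w|=j$, we have $wt\in S_{j+m}(g)$ if and only if $t\in S_m(g_w)$. In that case $w\in S_j(g)$.

Put $R=2H+2+A$. For $|t|=|t'|=\ell$ and $|u|\ge\alpha\ell/s$, write $ut\approx ut'$ if
$$|(W+\Phi_u)([t])-(W+\Phi_u)([t'])|\le Ra^\ell .$$
Since $\gamma^{|u|}\le a^\ell$, (2.3) gives our form of the exclusion principle:
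$$vut,\ vut'\in S_{|vu|+\ell}(g)\quad\Longrightarrow\quad ut\approx ut'.\tag{2.4}$$

### Separation of slopes

Ren and Shen [RS, Theorem A and Main Theorem] prove that, under our standing assumptions,
$$Y_u\not\equiv Y_{u'}\text{ on }\mathbb R\quad\text{for all distinct left-infinite words }u,u'.\tag{2.5}$$
This is their condition (H). Their function $Y(\cdot,j_1j_2\cdots)$ is our $-Y_{\cdots j_2j_1}$.

**Lemma 2.1.** *There are $K\in\mathbb N$ and $c_0>0$ such that, for all sufficiently long words $v,v'$ with different last digits,*
$$\max_{1\le j\le K}|(Y_v-Y_{v'})^{(j)}(z)|\ge c_0\qquad(z\in[0,1]).$$

*Proof.* Suppose first that $v,v'$ are infinite. The series for $Y_v$ converges uniformly on a complex strip about $\mathbb R$, and each term is periodic with mean zero. So $Y_v-Y_{v'}$ is analytic, and its averages over $[0,T]$ tend to $0$ as $T\to\infty$. By (2.5) it is not constant. Hence at each point some derivative of positive order is nonzero.

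The triples $(v,v',z)$ form a compact space on which each derivative is continuous. This gives $K$ and $c_0$. By (2.1), the bound passes to long finite words after halving $c_0$. ∎

**Lemma 2.2.** *Suppose $|G''|\le C_1$ on $[0,1]$. Let $0<\lambda\le1$, and let $p\ge0$ be an integer. Then*
$$\{z\in[0,1]:|G(z)|\le C_1b^{-p},\ |G'(z)|\ge\lambda\}$$
*meets at most $C\lambda^{-2}$ of the intervals $I_x$ with $|x|=p$, where $C$ depends only on $C_1$.*

*Proof.* Cut $[0,1]$ into $O(1/\lambda)$ pieces of length at most $\lambda/(2C_1)$. On a piece that meets the set, $|G'|\ge\lambda/2$. So the part of the set in that piece has diameter $O(b^{-p}/\lambda)$. ∎

## 3. An amplification lemma

For $S\subset\Lambda^n$ and an interval $J\subset\{1,\dots,n\}$, let $S|_J$ be the set of restrictions of words of $S$ to $J$. Call $S$ **$(h,\varepsilon)$-sparse** if
$$\#S|_J\le b^{h|J|+\varepsilon n}\quad\text{for every interval }J.$$
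Every set is $(1,\varepsilon)$-sparse.

Fix an integer $Q\ge1$. Suppose that for each $\ell$ we have a relation $\sim$ on $\Lambda^L$, where $L=(Q+1)\ell$. If $x\sim x'$, call $x'$ a *partner* of $x$.

Call $S\subset\Lambda^n$ **admissible** if, for every $\ell$,
$$vutw,\ vut'w'\in S,\quad|u|=Q\ell,\quad|t|=|t'|=\ell\quad\Longrightarrow\quad ut\sim ut'.$$

Say that the relations have **exponent $\beta\in(0,1)$** if for every $\eta\in(0,1)$ there are $\varepsilon>0$ and $\ell_0$ with the following property. For every $\ell\ge\ell_0$, every $h\in[0,1]$ and every $(h,\varepsilon)$-sparse $\mathcal A\subset\Lambda^L$, all but at most $b^{(h-2\varepsilon)L}$ words of $\mathcal A$ have at most $b^{(\beta h+\eta)\ell}$ partners in $\mathcal A$. We call the remaining words *exceptional*.

**Lemma 3.1.** *Suppose the relations have exponent $\beta$. For every $\eta>0$ there are $\varepsilon'>0$ and $n_0$ such that, for $n\ge n_0$ and $h\in[0,1]$, every admissible $(h,\varepsilon')$-sparse set $S\subset\Lambda^n$ satisfies*
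$$\#S\le b^{(\beta h+\eta)n}.$$

*Proof.* We prove the bound with $5\eta$ in place of $\eta$, for $\eta<1$ and $S\neq\emptyset$. Take $\varepsilon$ from the definition of exponent. Choose integers $M\ge\max(3/\varepsilon,Q/\eta)$ and $k_0\ge M^6/\eta$. Put $N=M^{2k_0}$ and $\varepsilon'=\eta/(2N)$.

By deleting fewer than $N$ final digits, we may assume that $N$ divides $n$. This changes $\#S$ by a bounded factor, and leaves an admissible $(h,2\varepsilon')$-sparse set.

For $0\le k\le k_0$, divide $\{1,\dots,n\}$ into $M^{2k}$ equal intervals, called *blocks of level $k$*. A *grid interval* is an interval that is a union of blocks of level $k_0$. There are at most $N^2$ grid intervals.

*Step 1: uniform fibres.* For $x\in S$ and a grid interval $J$, let $\nu_J(x)$ be the number of words of $S$ that agree with $x$ on $J$. By pigeonholing, there is $S'\subset S$ with
$$\#S'\ge(n+1)^{-N^2}\#S$$
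on which every $\lfloor\log_b\nu_J\rfloor$ is constant. The fibres over the elements of $S'|_J$ are disjoint subsets of $S$, and their sizes differ by a factor of at most $b$. Hence
$$\nu_J(x)\le\frac{b\,\#S}{\#S'|_J}\qquad(x\in S').\tag{3.1}$$

*Step 2: choice of scale.* For any interval $J$, put $e(J)=\log_b\#S'|_J$ and $h_J=e(J)/|J|\in[0,1]$. The function $e$ is monotone and subadditive.

Let $h_k$ be the function on $\{1,\dots,n\}$ that equals $h_J$ on each block $J$ of level $k$. Write $\mathbb E$ for the average over $\{1,\dots,n\}$. Subadditivity gives $\mathbb E(h_kh_{k+1})\ge\mathbb Eh_k^2$, so
$$\mathbb E(h_{k+1}-h_k)^2\le\mathbb Eh_{k+1}^2-\mathbb Eh_k^2 .$$
We may therefore fix $k<k_0$ with $\mathbb E(h_{k+1}-h_k)^2\le1/k_0$.

Call a block $J$ of level $k$ *good* if $|h_{k+1}-h_J|\le M^{-2}$ throughout $J$. On any other block of level $k$, the mean of $(h_{k+1}-h_k)^2$ is at least $M^{-6}$. So those other blocks have total length at most $\eta n$.

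Let $r$ be the length of a block of level $k+1$, and put $\ell=Mr$. Cut $\{1,\dots,n\}$ into consecutive *steps* of length $\ell$. Each block of level $k$ consists of $M$ steps. Call a step *regular* if it lies in a good block and is not among the first $Q$ steps of that block. The irregular steps have total length at most $2\eta n$.

The *window* $V$ of a regular step is the union of that step and the $Q$ preceding ones. It is a grid interval of length $L=(Q+1)\ell\ge n/N$.

Let $J$ be good. Covering by blocks of level $k+1$ gives $e(I)\le h_J|I|+3r$ for every interval $I\subset J$. For a window $V\subset J$, subadditivity gives
$$e(V)\ge h_J|J|-(h_J+M^{-2})(|J|-L)\ge h_JL-r .$$
Since $3r\le\varepsilon L$, the set $S'|_V$ is $(h_J,\varepsilon)$-sparse and has at least $b^{(h_J-\varepsilon)L}$ elements.

*Step 3: counting.* The exceptional words form a fraction at most $b^{-\varepsilon L}$ of $S'|_V$. Delete from $S'$ every word whose restriction to some window is exceptional. By (3.1), this deletes at most $Nb^{1-\varepsilon n/N}\#S$ words, which is less than $\#S'/2$ for large $n$. Call the remaining set $S''$.

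Count the words of $S''$ step by step from the left. By admissibility, a prefix has at most $b^{(\beta h_J+\eta)\ell}$ continuations through a regular step in $J$. It has at most $b^\ell$ continuations through any other step. Summing over the blocks of level $k$ gives
$$\log_b\#S''\le\beta\sum_Je(J)+3\eta n\le\beta(hn+2N\varepsilon'n)+3\eta n\le(\beta h+4\eta)n .$$
Finally, $\log_b\#S\le\log_b\#S''+O(\log n)$. ∎

## 4. Distribution of slopes

For $z,z'\in[-1,2]$, define the secant slope
$$\sigma_u(z,z')=\frac{\Phi_u(z)-\Phi_u(z')}{z-z'},\qquad\sigma_u(z,z)=Y_u(z).$$

**Proposition 4.1.** *For every $\eta>0$ there are $\varepsilon>0$ and $n_0$ with the following property. Let $n\ge n_0$, $h\in[0,1]$ and $z,z'\in[-1,2]$. Suppose $S\subset\Lambda^n$ is $(h,\varepsilon)$-sparse and the numbers $\sigma_x(z,z')$, $x\in S$, lie in an interval of length $\gamma^n$. Then $\#S\le b^{(\alpha h+\eta)n}$.*

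*Proof.* We apply Lemma 3.1 with $Q=1$, reading words from right to left. For $u,u',t\in\Lambda^\ell$, put
$$ut\sim u't\quad\Longleftrightarrow\quad|Y_u([t])-Y_{u'}([t])|\le R_0\gamma^\ell,$$
where $R_0$ is a large constant.

To check admissibility, let $x=vutw$ and $x'=v'u'tw$ belong to $S$. The set $\tau_{tw}([-1,2])$ lies within $2b^{-\ell}$ of $[t]$. Averaging (2.1) over the segment between $z$ and $z'$ gives
$$\sigma_x(z,z')-\sigma_{x'}(z,z')=\gamma^{|tw|}\big(Y_u([t])-Y_{u'}([t])+O(\gamma^\ell)\big).$$
Since $n\ge|tw|+\ell$, we get $ut\sim u't$ for a suitable $R_0$.

It remains to show that these relations have exponent $\alpha$. Fix $\eta\in(0,1)$, take $K$ from Lemma 2.1, and put
$$\theta_j=\frac\eta{10}\Big(\frac{\eta s}{16}\Big)^{j-1}\quad(1\le j\le K),\qquad\varepsilon=\frac{\eta s\theta_K}{100}.$$
Let $\ell$ be large, let $L=2\ell$, and let $\mathcal A\subset\Lambda^L$ be $(h,\varepsilon)$-sparse. If $h<\eta/2$, every word has at most $b^{(h+2\varepsilon)\ell}\le b^{\eta\ell}$ partners in $\mathcal A$. So assume $h\ge\eta/2$.

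*Step 1: tangencies are rare.* Call $x\in\mathcal A$ *degenerate* if it can be written as $x=v\zeta$, with $\eta\ell/2<m=|v|\le\ell$, so that the following holds. For some $v'\in\mathcal A|_{[1,m]}$ whose last digit differs from that of $v$, the function $G=Y_v-Y_{v'}$ satisfies
$$|G'([\zeta])|<b^{-\theta_1\ell}.$$
In that case Lemma 2.1 gives $j$, with $1\le j<K$, such that
$$|G^{(j)}([\zeta])|<b^{-\theta_j\ell},\qquad|G^{(j+1)}([\zeta])|\ge b^{-\theta_{j+1}\ell}.$$

Put $p=\lfloor\theta_j\ell\rfloor$ and $q=\lceil p/(1+s)\rceil\le m$, and let $\widetilde G=Y_{v\langle q\rangle}-Y_{v'\langle q\rangle}$. Since $j\ge1$, (2.1) shows that replacing $G$ by $\widetilde G$ changes both derivatives by $O(b^{-p})$. Apply Lemma 2.2 to $\widetilde G^{(j)}$. Given $v$ and $v'\langle q\rangle$, there are at most $Cb^{2\theta_{j+1}\ell}$ possibilities for the first $p$ digits of $\zeta$. The saving comes from $q<p$: a few digits of $v'$ nearly determine a larger number of digits of $x$.

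For fixed $m$ and $j$, choose in turn $v$, $v'\langle q\rangle$, the first $p$ digits of $\zeta$, and the rest of $\zeta$. By sparseness, the number of choices is at most
$$Cb^{h(L-p+q)+2\theta_{j+1}\ell+3\varepsilon L}.$$
We have $h(p-q)\ge\eta s\theta_j\ell/4-2$ and $2\theta_{j+1}=\eta s\theta_j/8$. By the choice of $\varepsilon$, the count is at most $Cb^{(h-3\varepsilon)L}$. Summing over $m$ and $j$, at most $C\ell b^{(h-3\varepsilon)L}$ words are degenerate.

*Step 2: counting pairs.* Let $x\in\mathcal A$ be nondegenerate, and let $x'\ne x$ be a partner in $\mathcal A$. Write $x=v\zeta$ and $x'=v'\zeta$, where $v,v'$ have length $m\le\ell$ and different last digits. The partners with $m\le\eta\ell/2$, together with $x$ itself, number at most $b^{\eta\ell/2}$. Call the other partners *distant*.

For a distant partner, (2.1) and nondegeneracy show that $G=Y_v-Y_{v'}$ satisfies
$$|G([\zeta])|\le R_0b^{-sm},\qquad|G'([\zeta])|\ge b^{-\theta_1\ell}.$$
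By Lemma 2.2, given $v$ and $v'$, there are at most $Cb^{2\theta_1\ell}$ possibilities for the first $\lfloor sm\rfloor$ digits of $\zeta$. So for each $m$, the number of such pairs $(x,x')$ is at most
$$Cb^{2hm+h(L-m-sm)+2\theta_1\ell+3\varepsilon L}\le Cb^{hL+\alpha h\ell+\eta\ell/5+3\varepsilon L}.$$
Hence the number of nondegenerate words with more than $\frac12b^{(\alpha h+\eta)\ell}$ distant partners is at most
$$C\ell b^{hL-4\eta\ell/5+3\varepsilon L}\le C\ell b^{(h-3\varepsilon)L}.$$
Together with Step 1, this shows that at most $b^{(h-2\varepsilon)L}$ words are exceptional when $\ell$ is large. ∎

Take $h=1$ and subdivide. For all $n$, all $z,z'\in[-1,2]$ and every interval $I$ with $|I|\ge\gamma^n$, we obtain
$$\#\{u\in\Lambda^n:\sigma_u(z,z')\in I\}\le C_\eta b^{(1+\eta)n}|I|.\tag{4.1}$$

## 5. A sharp bound for every slice

From now on $Q=\lceil3/s\rceil$.

**Proposition 5.1.** *For every $\eta>0$, all $g\in\mathcal G$ and all $n$,*
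$$\#S_n(g)\le C_\eta b^{(s+\eta)n}.$$

*Proof.* By (2.4), $S_n(g)$ is admissible for the relations $\approx$ on $\Lambda^L$, where $L=(Q+1)\ell$. By Lemma 3.1 with $h=1$, it suffices to show that these relations have exponent $s$.

Fix $\eta\in(0,1)$. Let $\varepsilon_1$ be given by Proposition 4.1 for $\eta_1=\eta/(4Q)$. Let $\varepsilon>0$ be small, let $\ell$ be large, and let $\mathcal A\subset\Lambda^L$ be $(h,\varepsilon)$-sparse.

For distinct partners $ut\approx ut'$ in $\mathcal A$, define the integer $m\in[0,\ell]$ by
$$b^{m-1}<b^\ell\,|[t]-[t']|\le b^m .$$
The partners of $ut$ with $m\le\eta\ell/2$, together with $ut$ itself, number at most $3b^{\eta\ell/2}$. We count the pairs with a fixed $m>\eta\ell/2$.

Let $x$ be the first $L-m$ digits of $ut$. Define $z,z'$ by $[ut]=\tau_xz$ and $[ut']=\tau_xz'$. Then
$$z\in[0,1),\qquad z'\in[-1,2),\qquad|z-z'|>1/b,$$
and $(x,z,z')$ determines the pair. The fractional parts of $z,z'$ are given by the last $m$ digits of $t,t'$. So there are at most $3b^{2hm+2\varepsilon L}$ possibilities for $(z,z')$.

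Evaluate $W([ut])-W([ut'])$ using (2.2) with $g=0$, once with $w=u$ and once with $w=x$. This gives
$$|(W+\Phi_x)(z)-(W+\Phi_x)(z')|\le Ra^m .$$
Put $q=\lfloor\alpha m/s\rfloor\le Q\ell\le|x|$. Since $a^m\le\gamma^q$, (2.1) yields
$$\Big|\sigma_{x\langle q\rangle}(z,z')+\frac{W(z)-W(z')}{z-z'}\Big|\le C\gamma^q .$$

The words $x\langle q\rangle$ lie in a restriction of $\mathcal A$ that is $(h,\varepsilon L/q)$-sparse. Since $q\ge\alpha\eta\ell/4$, we can choose $\varepsilon$ so that $\varepsilon L/q\le\varepsilon_1$. For fixed $(z,z')$, Proposition 4.1 then leaves at most $Cb^{(\alpha h+\eta_1)q}$ possibilities for $x\langle q\rangle$. The rest of $x$ has at most $b^{h(L-m-q)+\varepsilon L}$ possibilities.

Since $m-sq\le sm+1$, the number of pairs is at most
$$Cb^{hL+h(m-sq)+\eta_1q+3\varepsilon L}\le Cb^{hL+sh\ell+\eta\ell/4+3\varepsilon L}.$$
Now sum over $m$. The number of words with more than $b^{(sh+\eta)\ell}$ partners is at most $C\ell b^{hL-3\eta\ell/4+3\varepsilon L}$. For small $\varepsilon$ and large $\ell$, this is at most $b^{(h-2\varepsilon)L}$. ∎

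**Corollary 5.2.** *Let $F=W+g$ with $g\in\mathcal G$. For every interval $I\subset[0,1]$ and all $y\in\mathbb R$, $\delta>0$ and $\eta\in(0,1)$,*
$$|\{z\in I:|F(z)-y|\le\delta\}|\le C_\eta|I|\Big(\frac\delta{|I|^\alpha}\Big)^{1-\eta}\le C_\eta|I|^s\delta^{1-\eta}.\tag{5.1}$$

*Proof.* Suppose $I=[0,1]$. The case $\delta>1$ is trivial. If $a^{n+1}<\delta\le a^n$, the measure is at most $b^{-n}\#S_n(g-y)$, and Proposition 5.1 applies. In general, cover $I$ by at most two intervals $I_w$ of comparable length and rescale by (2.2). ∎

**Proof of Theorem 1(b).** For any word $w$, the set $F^{-1}(y)\cap I_w$ is covered by the intervals $I_{wt}$ with $t\in S_m((g-y)_w)$. There are at most $C_\eta b^{(s+\eta)m}$ of these, and each has length $b^{-m}|I_w|$. ∎

**Proof of Corollary 3.** Take a square of side $\rho\le1$ and cut it into columns of width $r\le\rho$. Put $\delta=\max(\rho,r^\alpha)$. By (5.1) and Hölder continuity, the graph meets at most $C(\rho/r)(\delta/\rho^\alpha)^{1-\eta}$ columns. Within each column it is covered by $C\min(\rho,r^\alpha)/r$ squares of side $r$. The product of these bounds is
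$$C(\rho/r)^{2-\alpha}(\rho^\alpha/\delta)^\eta\le C(\rho/r)^{2-\alpha+\alpha\eta}.$$
This proves the upper bound. The lower bound follows from (5.1) with $\delta=|I|$ and the mass distribution principle. ∎

## 6. Existence of the local time

Fix a smooth $\psi\ge0$ supported in $[-1,1]$ with integral $1$. Write $\psi_\delta=\delta^{-1}\psi(\cdot/\delta)$, and use the same notation for other kernels. Put $\omega=\psi_a-\psi$, which has integral $0$. Let $\mu^g$ be the occupation measure of $W+g$, and set
$$\Delta_ng=\mu^g*\omega_{a^n}=\mu^g*\psi_{a^{n+1}}-\mu^g*\psi_{a^n}.$$

We record three facts. By (2.2),
$$\Delta_{j+m}g(y)=\gamma^j\sum_{|w|=j}\Delta_mg_w(a^{-j}y).\tag{6.1}$$
By the definition of a slice and Proposition 5.1,
$$|\Delta_ng(y)|+a^n|(\Delta_ng)'(y)|\le C\gamma^n\#S_n(g-y)\le C_\eta b^{\eta n}.\tag{6.2}$$
Finally, if $|g-\tilde g|\le\epsilon$ on $[0,1]$, then
$$\|\Delta_ng-\Delta_n\tilde g\|_1\le Ca^{-n}\epsilon,\qquad\|\Delta_ng-\Delta_n\tilde g\|_\infty\le Ca^{-2n}\epsilon.\tag{6.3}$$
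Adding a constant to $g$ only translates $\Delta_ng$.

**Proposition 6.1.** *There is $c_1>0$ such that $\|\Delta_ng\|_1\le Cb^{-c_1n}$ for all $g\in\mathcal G$ and all $n$.*

*Proof.* Let $n$ be large, and put
$$m=\Big\lfloor\frac n{Q+1}\Big\rfloor,\qquad j=n-m,\qquad q=\Big\lfloor\frac{\alpha m}{s+1/2}\Big\rfloor,$$
$$\delta=a^m,\qquad\lambda=\gamma^q,\qquad\rho=b^{-q/2}.$$
Then $\delta\asymp\lambda\rho$. Also $j\ge Qm\ge q+q/s$, so $\gamma^{j-q}\le\rho^2$.

By (6.1), $\|\Delta_ng\|_1$ is at most the average of $\|\Delta_mg_{uv}\|_1$ over $|u|=j-q$ and $|v|=q$. Fix $v$. For $|\theta|\le\kappa$, put
$$g^\theta(z)=\Phi_v(z)+\lambda\theta z,\qquad F_\theta=W+g^\theta .$$
Note that $g^\theta\in\mathcal G$. By (2.1) and (2.2),
$$g_{uv}'=Y_v+\lambda Y_u([v])+O(\lambda\rho^2)\quad\text{a.e. on }[0,1].$$
So (6.3) gives
$$\|\Delta_mg_{uv}\|_1\le\|\Delta_mg^\theta\|_1+C\rho$$
for every $\theta\in[-\kappa,\kappa]$ within $\rho^2$ of $Y_u([v])$. Average over these $\theta$, and then over $u$, using (4.1) with $z=z'=[v]$. We get
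$$b^{-(j-q)}\sum_u\|\Delta_mg_{uv}\|_1\le C\rho+C_\eta b^{\eta n}\int_{-\kappa}^\kappa\|\Delta_mg^\theta\|_1\,d\theta.\tag{6.4}$$

Let $\chi=\omega*\omega(-\,\cdot)$. Then
$$\|\Delta_mg^\theta\|_2^2=\int_0^1\!\!\int_0^1\chi_\delta\big(F_\theta(z)-F_\theta(z')\big)\,dz\,dz'.$$
Since $\chi$ has integral $0$, it has a primitive $X$ supported in $[-2,2]$. For $z\ne z'$,
$$\int_{-\kappa}^\kappa\chi_\delta\big(F_\theta(z)-F_\theta(z')\big)\,d\theta=\frac1{\lambda(z-z')}\Big[X\Big(\frac{F_\theta(z)-F_\theta(z')}\delta\Big)\Big]_{\theta=-\kappa}^{\theta=\kappa}.$$
This has modulus at most $C\min\{\delta^{-1},(\lambda|z-z'|)^{-1}\}$. It vanishes unless $|F_\theta(z)-F_\theta(z')|\le2\delta$ for $\theta=\kappa$ or $\theta=-\kappa$.

For fixed $z'$, apply (5.1) to $F_{\pm\kappa}$, treating $|z-z'|\le\rho^{1/2}$ and $|z-z'|>\rho^{1/2}$ separately. This gives
$$\int_{-\kappa}^\kappa\|\Delta_mg^\theta\|_2^2\,d\theta\le C_\eta\big(\delta^{-1}\rho^{s/2}+\lambda^{-1}\rho^{-1/2}\big)\delta^{1-\eta}\le C_\eta\rho^{s/2}\delta^{-\eta}.$$
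The functions $\Delta_mg^\theta$ are supported in a fixed bounded interval. By Cauchy–Schwarz, the right side of (6.4) is therefore at most $C_\eta b^{2\eta n}\rho^{s/4}$. Since $q\ge cn$, a small choice of $\eta$ finishes the proof. ∎

**Proof of Theorem 1(a).** By Proposition 6.1 and (6.2),
$$\|\Delta_ng\|_p^p\le\|\Delta_ng\|_1\|\Delta_ng\|_\infty^{p-1}\le C_pb^{-c_1n/2}.$$
So $\mu^g*\psi_{a^n}$ converges in $L^p$. It also converges weakly to $\mu^g$. Hence $\mu^g$ has the density
$$f^g=\mu^g*\psi+\sum_{n\ge0}\Delta_ng,\qquad\text{and}\qquad\sup_{g\in\mathcal G}\|f^g\|_p<\infty.\tag{6.5}$$
∎

**Proof of Theorem 1(c).** Write $f=f^g$. For $|w|=n$, the image under $F$ of Lebesgue measure on $I_w$ has density
$$f_w(y)=\gamma^nf^{g_w}(a^{-n}y).$$
For almost every $y$, the following hold for all $w$:
$$f_w(y)=\sum_{i\in\Lambda}f_{wi}(y)<\infty,\qquad f_w(y)=0\ \text{ if }y\notin F(I_w).\tag{6.6}$$

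*Positivity* (compare [MS]). By (6.5) with $p=2$ and Cauchy–Schwarz, $|\{f^{g_w}>0\}|\ge c$. So $f>0$ on a subset of $F(I_w)$ of measure at least $ca^n$, while $\operatorname{diam}F(I_w)\le Ha^n$. Thus no point of $F([0,1])$ is a Lebesgue density point of $\{f=0\}$. Hence $f>0$ almost everywhere on $F([0,1])$.

*Dimension.* By (6.5) and Chebyshev's inequality,
$$\big|\{y:\max_{|w|=n}f_w(y)>\gamma^nb^{\eta n}\}\big|\le C_pb^{(1-\eta p)n}.$$
Take $p=2/\eta$ and apply the Borel–Cantelli lemma. For almost every $y$, we get $f_w(y)\le C_{y,\eta}|I_w|^{s-\eta}$ for all $w$.

By (6.6), the numbers $f_w(y)$ are the cylinder masses of a measure on $\Lambda^{\mathbb N}$. Let $\nu_y$ be its image in $[0,1]$ under the base-$b$ expansion. It has mass $f(y)$, is supported on $F^{-1}(y)$, and satisfies $\nu_y(I)\le C_{y,\eta}'|I|^{s-\eta}$ for all intervals $I$. The mass distribution principle gives $\dim_HF^{-1}(y)\ge s-\eta$ for almost every $y\in F([0,1])$. Let $\eta\to0$ along a sequence. The upper bound is part (b). ∎

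## 7. Continuity of the local time

Assume now that $\alpha<1/2$, that is, $2s>1$. We upgrade Proposition 6.1 to a uniform bound. The key step is that the last digits of the words in a slice cannot concentrate on a small set.

**Lemma 7.1.** *For every $d>0$ there are $T\ge1$ and $c>0$ with the following property. Let $\ell\ge1$, $n\ge T\ell$ and $g\in\mathcal G$. Let $B\subset\Lambda^\ell$ satisfy $\#B\le b^{(1-d)\ell}$. Then for every $\eta>0$,*
$$\#\{x\in S_n(g):x\langle\ell\rangle\in B\}\le C_{d,\eta}\,b^{(s+\eta)n-c\ell}.$$

*Proof.* For $d>1$ the set $B$ is empty, and there is nothing to prove. We show that the statement for $d'$ implies the statement for $d$ whenever $d'<2sd$. Since $2s>1$, finitely many applications reach any $d>0$.

Bounded $\ell$ is covered by Proposition 5.1, so let $\ell$ be large. Fix a small $\theta>0$. Put $L=\lceil\ell/s\rceil$, so that $L-\ell\ge\alpha\ell/s$. Let $B'\subset\Lambda^L$ consist of the words $ut$ with $t\in B$ such that $ut\approx ut'$ for at least $b^{(s-\theta)\ell}$ words $t'\in B$.

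Let $n\ge L$, and consider the words of $S_n(g)$ that end in $B$ but not in $B'$. By (2.4), each prefix in $S_{n-\ell}(g)$ has at most $b^{(s-\theta)\ell}$ such extensions. So there are at most $C_\eta b^{(s+\eta)n-\theta\ell}$ of these words. The words ending in $B'$ are controlled by the statement for $d'$, once we prove
$$\#B'\le b^{(1-d')L}.\tag{7.1}$$

Put $r=b^{-2\theta\ell/s}$, and fix $ut\in B'$. Suppose $ut\approx ut'$ and $|[t]-[t']|\le r$. Then $I_{t'}$ lies within $2r$ of $[t]$, and on $I_{t'}$ the function $W+\Phi_u$ is within $Ca^\ell$ of its value at $[t]$. By (5.1) with $\eta=\theta/2$, the number of such $t'$ is at most
$$Cb^\ell r^sa^{(1-\theta/2)\ell}\le\tfrac12b^{(s-\theta)\ell}.$$
Hence there are at least $\frac12b^{(s-\theta)\ell}\#B'$ triples $(u,t,t')$ with
$$t,t'\in B,\qquad|[t]-[t']|>r,\qquad ut\approx ut'.$$

For fixed $t,t'$, these conditions confine $\sigma_u([t],[t'])$ to an interval of length $2Ra^\ell/r\ge\gamma^{L-\ell}$. By (4.1), there are at most $Cb^{(1+\theta)(L-\ell)}a^\ell/r$ choices of $u$. There are at most $b^{2(1-d)\ell}$ choices of $(t,t')$. Therefore
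$$\begin{aligned}\log_b\#B'&\le2(1-d)\ell+(L-\ell)-\alpha\ell-s\ell+O(\theta\ell)+O_\theta(1)\\&=(1-2sd+O(\theta))L+O_\theta(1).\end{aligned}$$
This proves (7.1) for small $\theta$ and large $\ell$. ∎

**Proposition 7.2.** *There is $c_2>0$ such that $\|\Delta_ng\|_\infty\le Cb^{-c_2n}$ for all $g\in\mathcal G$ and all $n$.*

*Proof.* Put $\theta=c_1/8$ and $d=3\theta/(Q+1)$, and take $T,c$ from Lemma 7.1. For large $n$, let
$$m=\Big\lfloor\frac n{T(Q+1)}\Big\rfloor,\qquad\ell=(Q+1)m,\qquad j=n-m .$$
For $u\in\Lambda^{Qm}$, let $Z_u=\{y:|\Delta_m\Phi_u(y)|>b^{-\theta m}\}$. Define
$$B=\{ut:\ |u|=Qm,\ |t|=m,\ \operatorname{dist}((W+\Phi_u)(I_t),Z_u)\le2a^m\}.$$

We first bound $\#B$. By (6.2), $|\Delta_m\Phi_u|\ge\frac12b^{-\theta m}$ within distance $C^{-1}a^mb^{-2\theta m}$ of each point of $Z_u$. By Proposition 6.1, a maximal $a^m$-separated subset of $Z_u$ therefore has at most $Ca^{-m}b^{(3\theta-c_1)m}$ points. By Proposition 5.1, each of these points accounts for at most $Cb^{(s+\theta)m}$ words $t$. Thus
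$$\#B\le Cb^{\ell-4\theta m}\le b^{(1-d)\ell}.$$

Since $\mathcal G$ is closed under adding constants, it suffices to estimate
$$\Delta_ng(0)=\gamma^j\sum_{w\in S_j(g)}\Delta_mg_w(0).$$
For $w$ in this sum, put $u=w\langle Qm\rangle$ and $y_w=-g_w(0)$. By (2.3),
$$|g_w-(\Phi_u-y_w)|\le A\gamma^{Qm}\le Aa^{3m}\quad\text{on }[0,1].\tag{7.2}$$

If $y_w\notin Z_u$, then (6.3) gives $|\Delta_mg_w(0)|\le b^{-\theta m}+Ca^m$. By Proposition 5.1, these $w$ contribute at most $C_\eta b^{\eta n}(b^{-\theta m}+a^m)$.

If $y_w\in Z_u$, use the bound $|\Delta_mg_w(0)|\le C\gamma^m\#S_m(g_w)$ from (6.2). For each $t\in S_m(g_w)$, we have $wt\in S_n(g)$, and (7.2) shows that $ut\in B$. By Lemma 7.1, these $w$ contribute at most
$$C\gamma^n\#\{x\in S_n(g):x\langle\ell\rangle\in B\}\le C_\eta b^{\eta n-c\ell}.$$

Both $m$ and $\ell$ are comparable to $n$, with constants independent of $\eta$. A small choice of $\eta$ finishes the proof. ∎

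**Proof of Theorem 2.** By Proposition 7.2, the series in (6.5) converges uniformly, and $\|f^g\|_\infty\le C$ for all $g\in\mathcal G$. Using also (6.2), for $|y-y'|\le1$ we get
$$|f(y)-f(y')|\le C\sum_{n\ge0}\min\{b^{-c_2n},\,b^n|y-y'|\}\le C|y-y'|^{c_2/(1+c_2)}.$$
So $f$ is Hölder continuous.

The functions $f_w$ are now continuous and satisfy $f_w\le C|I_w|^s$, and (6.6) holds for every $y$. Hence $\nu_y$ is defined for every $y$ and satisfies $\nu_y(I)\le C|I|^s$. This gives $\mathcal H^s(F^{-1}(y))\ge cf(y)$.

In the other direction,
$$b^{-n}\#S_n(g-y)\le\mu^g\big([y-(H+1)a^n,\,y+(H+1)a^n]\big)\le Ca^n .$$
So $F^{-1}(y)$ is covered by $Cb^{sn}$ intervals of length $b^{-n}$, and $\mathcal H^s(F^{-1}(y))\le C$.

Finally, lift Lebesgue measure on $[0,1]$ to the graph of $F$. Since $f_w\le Cb^{-sn}$ for $|w|=n$, a square of side $b^{-n}$ has mass at most $Cb^{-sn}b^{-n}=Cb^{-(2-\alpha)n}$. The mass distribution principle gives $\mathcal H^{2-\alpha}(\operatorname{graph}F)>0$. Finiteness follows from the $\alpha$-Hölder continuity of $F$. ∎
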